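\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\C{\mathbf C}
\def\F{\mathbf F}
\def\W{\mathcal W}
\def\FF{\mathcal F}
\def\E{\mathcal E}
\def\KK{\mathfrak K}
\def\Sym{\mathfrak S}
\def\Aut{\operatorname{Aut}}
\def\Out{\operatorname{Out}}
\def\A{\operatorname{A}}
\def\eps{\varepsilon}
\def\ra{\rightarrow}
\def\qed{\hfill$\square$\medskip}

\begin{document}
\begin{center}
{\large\bf Quadratic twists of local systems, embedding problems with classical kernel, and the inverse Galois problem for extensions of classical groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\section{Introduction}

In this article we construct regular solutions of Galois embedding problems whose kernel is a classical simple group of large dimension over a given finite field of odd order. The ground field is any field of characteristic $0$, and its Galois group may act through diagonal, field and graph automorphisms. We apply this to the inverse Galois problem for finite groups assembled from such simple groups, and to Shafarevich's conjecture.

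\medskip

{\sc Definition.-} {\it Let $K$ be a field and $G_K$ its absolute Galois group. An {\rm embedding problem} over $K$ is a pair of surjections $\varphi:G_K\ra H$ and $\pi:E\ra H$, with $E$ finite. Its {\rm kernel} is $N=\ker\pi$. A {\rm solution} is a surjection $\psi:G_K\ra E$ with $\pi\psi=\varphi$. A {\rm regular solution} is a solution $\psi$ of the induced problem over $K(T)$ such that $\psi(G_{\bar K(T)})=N$.}

\medskip

Homomorphisms of profinite groups are assumed continuous. Over a Hilbertian field, a regular solution specializes to a solution.

\medskip

{\sc Example.-} For $H=1$, a regular solution is a regular extension of $K(T)$ with group $N$. If $N$ has trivial centre, then $E=H\times_{\Out N}\Aut N$. A regular solution is then a homomorphism $G_{K(T)}\ra\Aut N$ that lifts the outer action $G_K\ra\Out N$ and maps $G_{\bar K(T)}$ onto $N$. Specializing $T$ shows that this is possible only if the outer action lifts to a homomorphism $G_K\ra\Aut N$.

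\medskip

Mestre [1] proved that every sufficiently general extension with group ${\rm L}_3(2)$ is a fibre of a regular extension of $K(T)$. This is a case of the Beckmann--Black problem, in which a constant extension is prescribed as a fibre. In the conjecture of D\`ebes and Deschamps [3] it is prescribed as a quotient: every split embedding problem, over every field, should have a regular solution. That conjecture contains both the regular inverse Galois problem and Shafarevich's conjecture. It is known for abelian kernels, and over large fields (Pop [4]).

By a {\it classical simple group of dimension $n$ over $\F_q$} we mean one of
$${\rm PSL}_n(q),\quad {\rm PSU}_n(q),\quad {\rm PSp}_n(q),\quad \Omega_n(q),\quad {\rm P}\Omega^\pm_n(q).$$

{\sc Theorem 1.-} {\it Let $q$ be an odd prime power and $b\geq1$. There is an integer $n_0(q,b)$ with the following property. Let $S$ be a classical simple group of dimension $n\geq n_0(q,b)$ over $\F_q$, let $K$ be a field of characteristic $0$, and let $\rho_0:G_K\ra\Aut S$ have image of order at most $b$. Then there is a homomorphism $\rho:G_{K(T)}\ra\Aut S$, congruent to $\rho_0$ modulo $S$, such that $\rho(G_{\bar K(T)})=S$.}

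\medskip

We shall see that $S$ has a supplement in $\Aut S$ of order at most a constant $b(q)$. Call $S$ {\it large} if $q$ is odd and $n\geq n_0(q,b(q))$. For each odd $q$, all but finitely many simple groups of Lie type over $\F_q$ are large.

\medskip

{\sc Theorem 1'.-} {\it Let $S$ be large and let $K$ have characteristic $0$. Assume that $\Aut S$ splits over $S$, or that $G_K$ is projective. Then every embedding problem over $K$ whose kernel is a power of $S$ has a regular solution.}

\medskip

The groups for which $\Aut S$ splits over $S$ are determined in [13]. For ${\rm PSL}_n(p^c)$ the condition is $\gcd(d,(p^c-1)/d,c)=1$, where $d=\gcd(n,p^c-1)$. Over an odd prime field the only classical exceptions are the groups ${\rm P}\Omega^-_{4m}(p)$. Some hypothesis is needed in Theorem 1' (see Section 6).

There are two applications.

\bigskip

\begin{center}
I. {\sc The inverse Galois problem}
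\end{center}

Many classical groups of large dimension have been realized regularly over $\Q$ by braid actions and middle convolution (V\"olklein [6], Dettweiler and Reiter [7]). Dettweiler and Reiter [8] reach ${\rm SL}_n(q)$ for odd $q>3$ and $n>8\phi(q-1)+11$, with $\phi$ Euler's function. Nesterov [9] obtains explicit families of groups ${\rm PSL}_n(q)$ and ${\rm PSU}_n(q)$ over $\Q$, and Zywina [10] treats many orthogonal groups over prime fields.

Realizing a simple group is not enough to realize the groups that have it as a composition factor. For that one must solve embedding problems with an arbitrary outer action. The usual tool is Matzat's notion of a GAR realization ([5], Chapter IV; see also [6]). Such realizations are known for the alternating groups $A_m$ with $m\neq6$, but only for special families of groups of Lie type.

\medskip

{\sc Theorem 2.-} {\it Let $N$ be a finite group each of whose composition factors $S$ is large, with $\Aut S$ split over $S$. Then every embedding problem with kernel $N$, over a field of characteristic $0$, has a regular solution.

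In particular $N$ is the Galois group of a regular extension of $\Q(T)$. If $N$ is normal in a finite group $E$, and $E/N$ is a Galois group over $\Q$ (resp. regularly over $\Q(T)$), then so is $E$.}

\medskip

The next statement has no splitting hypothesis.

\medskip

{\sc Theorem 2'.-} {\it If $S$ is large, every group between $S$ and $\Aut S$ is a Galois group over every number field.}

\bigskip

\begin{center}
II. {\sc Shafarevich's conjecture}
\end{center}

Shafarevich conjectured that the absolute Galois group of $\Q^{\rm ab}$ is free. By a theorem of Iwasawa, this means that every embedding problem over $\Q^{\rm ab}$ has a solution. Iwasawa settled the case of solvable kernels, and GAR realizations give further cases [5]. The field $\Q^{\rm ab}$ is Hilbertian and has projective Galois group, so the following applies to it.

\medskip

{\sc Theorem 3.-} {\it Let $K$ be a Hilbertian field of characteristic $0$ with $G_K$ projective. An embedding problem over $K$ has a solution as soon as each composition factor of its kernel is cyclic or large. In particular, every finite group with such composition factors is a Galois group over $\Q^{\rm ab}$.}

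\medskip

{\sc Remark.-} Our solutions come from the cohomology of the quadratic twists of a local system on a curve. The twists form a rational family whatever the genus of the curve. We may therefore use any curve, and a suitable one carries a local system with whatever outer action and local behaviour we need. The difficulty is to obtain the prescribed outer action exactly. We measure it by a class in a Grothendieck group, which is constant along the family and can be computed at a degenerate fibre.

This last principle is the one Mestre used in [2] for the double cover of $A_n$. Families of twists were studied by Katz [11]. The use of pseudo-reflections and unipotent elements to determine their monodromy modulo $p$ follows Hall [12]. Passing to a rational double cover to shrink the monodromy is a standard device, used for instance in [10].

\section{The space $V$}

Let $k=\F_q$, of odd characteristic $p$. We treat four cases together. Each is given by a ring $R$ with an involution $z\mapsto\bar z$ and by a sign $\eps$.
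$$\begin{array}{c|c|c|c|c}
\hbox{case}&R&\hbox{involution}&\eps&\Omega(V)\\ \hline
{\rm L}&k\times k&\hbox{exchange}&1&{\rm SL}_n(q)\\
{\rm U}&\F_{q^2}&z\mapsto z^q&1&{\rm SU}_n(q)\\
{\rm Sp}&k&\hbox{identity}&-1&{\rm Sp}_n(q)\\
{\rm O}&k&\hbox{identity}&1&\Omega_n(q),\ \Omega^\pm_n(q)
\end{array}$$
An {\it $\eps$-space} is a free $R$-module $V$ of finite rank, called its dimension, with a nondegenerate $\eps$-hermitian form. In case L it is the sum of a vector space $V^\natural$ over $k'=k$ and of its dual. In the other cases put $V^\natural=V$ and $k'=R$. We call $V^\natural$ the {\it natural module}.

The isometry group $I(V)$ has a homomorphism $\nu$ to a finite abelian group $J$, of order prime to $p$ and independent of $V$. It is the determinant in cases L and U, it is trivial in case Sp, and it is the pair (determinant, spinor norm) in case O. It is compatible with orthogonal sums, and is onto if $\dim V\geq2$. Its kernel $\Omega(V)$ contains every unipotent isometry.

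A {\it semisimilitude of type} $(\theta,\mu)$ is an additive bijection $a$ of $V$ such that
$$a(zv)=\theta(z)a(v),\qquad (av,aw)=\mu\,\theta((v,w)),$$
where $\theta$ is an automorphism of $R$ commuting with the involution and $\mu\in k^*$. These maps form a group $\A(V)$. Conjugation by $a$ acts on $J$ in a way that depends only on $(\theta,\mu)$. For $n>8$, the classical simple groups are the groups $S=\Omega(V)/{\rm centre}$, and $\Aut S=\A(V)/R^*$ ([14], Chapter 2).

\medskip

Fix a finite group $\Delta$, an extension $1\ra R^*\ra\hat\Delta\ra\Delta\ra1$, and a type $(\theta,\mu)$ for each element of $\hat\Delta$. A {\it $\Delta$-space} is an $\eps$-space on which $\hat\Delta$ acts by semisimilitudes of these types, with $R^*$ acting by scalars. We assume that a nonzero $\Delta$-space exists.

Fix also a field $K$ of characteristic $0$ and a homomorphism $\varphi:G_K\ra\Delta$. Put $\hat G=G_K\times_\Delta\hat\Delta$. A {\it twisted space} is defined like a $\Delta$-space, with $\hat G$ in place of $\hat\Delta$.

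Let $(X,\rho)$ and $(X',\rho')$ be twisted spaces and $u:X\ra X'$ an isometry. Then
$$\sigma\longmapsto\nu\bigl(u^{-1}\rho'(\sigma)\,u\,\rho(\sigma)^{-1}\bigr)$$
is a cocycle on $G_K$. Its class $\langle X,X'\rangle\in H^1(G_K,J)$ does not depend on $u$. It is additive for orthogonal sums, and $\langle X,X''\rangle=\langle X,X'\rangle+\langle X',X''\rangle$. Say that $X\sim X'$ if $X$ and $X'$ are isometric and $\langle X,X'\rangle=0$. By Witt's theorem, the equivalence classes form a cancellative monoid under $\perp$. Let $\KK$ be its Grothendieck group, and $\KK_\Delta$ the subgroup generated by the $\Delta$-spaces. Put $e=2|J|$.

If $\hat G$ acts semilinearly on a free $R$-module $X_0$, with $R^*$ acting by scalars, the hyperbolic space ${\bf H}(X_0)$ is a twisted space in a unique way extending this action and preserving the dual summand.

\medskip

{\sc Lemma 1.-} {\it
a) If $\dim X\geq2$ and $[X]=[X']$, some isometry $X\ra X'$ makes $\rho$ and $\rho'$ congruent modulo $\Omega(X)$.

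b) The map $\dim:\KK\ra\Z$ is injective on $e\KK$, and the group $\KK_\Delta$ is finitely generated of rank $1$.

c) If $X_0\subset X$ is a stable, free, totally isotropic submodule, then
$$[X]=[X_0^\perp/X_0]+[{\bf H}(X_0)].$$
The class $[{\bf H}(X_0)]$ depends only on the action on $X_0$ modulo ${\rm SL}(X_0)$.}

\medskip

{\it Proof.} Part a) holds because $\nu$ is onto.

If $\dim X=\dim X'$, then $X\perp X$ and $X'\perp X'$ are isometric, and $H^1(G_K,J)$ is killed by $|J|$. So $e$ kills the kernel of $\dim$, which gives the first claim of b). There are at most two isometry types in each dimension, and for $\Delta$-spaces $\langle X,X'\rangle$ comes from the finite group $H^1(\Delta,J)$. So $\dim$ has finite kernel on $\KK_\Delta$.

For c), choose an isometry $X\simeq(X_0^\perp/X_0)\perp{\bf H}(X_0)$ adapted to $X_0$. The two actions differ by unipotent isometries. Finally, ${\rm SL}(X_0)$ is generated by unipotent elements. \qed

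Let $Y$ be a geometrically connected $K$-variety. A {\it twisted local system} on $Y$ is defined like a twisted space, with the group $\pi_1(Y)\times_\Delta\hat\Delta$. If $\varphi$ is onto and cuts out the field $L$, this is just a local system on $Y_L$ with a compatible semilinear action of $\hat\Delta$. So the usual cohomological operations apply to it.

Its fibres at $K$-points are twisted spaces. So are its fibres at $K((\lambda))$-points, once we choose a section $G_K\ra G_{K((\lambda))}$. If the geometric monodromy lies in $\Omega$, the representation modulo $\Omega$ factors through $\hat G$. All these fibres then have the same class in $\KK$, which we call {\it the class} of the local system.

\section{Proof of Theorem 1}

In this section $K$ is the fixed field of $\Delta$ acting on $\Q((x_\delta)_{\delta\in\Delta})$ by permuting the variables, and $\varphi$ is the corresponding surjection. We embed $K$ in $\C$.

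\medskip

{\sc Theorem 1''.-} {\it For every $\Delta$-space $V$ of sufficiently large dimension, there is a dense open subset $Y^0$ of an affine space over $K$, and a twisted local system on $Y^0$ whose geometric monodromy group is $\Omega$ and whose class is $[V]$.}

\medskip

Let us first deduce Theorem 1. Take for $\Delta$ the image of $\rho_0$, and for $\hat\Delta$ its preimage in $\A(V)$. For given $q$ and $b$ there are finitely many possible data $(\hat\Delta,\theta,\mu)$, so ``sufficiently large'' depends only on $q$ and $b$. By Lemma 1a), dividing by $R^*$ gives a homomorphism $\pi_1(Y^0)\ra\Aut S$ that is congruent to $\varphi$ modulo $S$ and has geometric image $S$. By Bertini's theorem the same holds on a general $K$-line.

This cover of the line spreads out over a dense open subset of the quotient of $\mathbf A^{|\Delta|}_\Q$ by $\Delta$, with the same geometric monodromy in every fibre. By Hilbert's Theorem 90, every $\Delta$-torsor over a field of characteristic $0$ is induced by a point of this open subset. Specializing at such a point gives Theorem 1.

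\subsection{Two local transformations}

Let $\W$ be a local system on the complement of finitely many punctures in a curve $Z$, and let $j$ be the inclusion of this complement. We write $H^1(Z,\W)$ for the geometric cohomology group $H^1(Z,j_*\W)$, and similarly with compact supports. For $Z$ smooth and proper it is dual to $H^1(Z,\W^\vee(1))$.

\medskip

{\sc Lemma 2.-} {\it Let $Z$ be a compact Riemann surface, $W$ the fibre of $\W$, and $Z'\subset Z$ an open subset. Put $\Phi=H^1_c(Z',\W)$. Consider two situations.

a) $Z'$ is an annulus without punctures on which $\W$ is constant, and $\tau$ is the Dehn twist. Then $\Phi\simeq W$, and $\tau$ acts trivially on $\Phi$.

b) $Z'$ is a disc with two punctures whose standard loops $\gamma_1,\gamma_2$ act by the same element $g$, and $\tau$ is the half twist. Then $\Phi\simeq(g-1)W$, and $\tau$ acts on $\Phi$ as $-g$. If $g$ is unipotent, $\Phi\ra H^1(Z',\W)$ is bijective.

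In both, if $\W$ and $\W^\vee$ have no nonzero section on $Z-Z'$, then $\Phi$ injects into $H^1(Z,\W)$ and is the image of $\tau-1$.}

\medskip

{\it Proof.} The map $\tau-1$ factors as
$$H^1(Z,\W)\ra H^1(Z',\W)\stackrel{\rm var}{\longrightarrow}\Phi\ra H^1(Z,\W).$$
Under the last hypothesis the third arrow is injective, and by duality the first is onto. In a), var is bijective by the Picard--Lefschetz formula, and the core of the annulus has self-intersection $0$.

In b), put $I=(g-1)W$ and describe a cocycle by its values $(c_1,c_2)\in I^2$ on $\gamma_1,\gamma_2$. Then $c_1-c_2$ identifies $H^1(Z',\W)$ with $I$. The space $\Phi$ consists of the cocycles $(-gx,x)$ with $x\in I$, which are those vanishing on $\gamma_1\gamma_2$. The half twist sends $(\gamma_1,\gamma_2)$ to $(\gamma_1\gamma_2\gamma_1^{-1},\gamma_1)$, hence $(c_1,c_2)$ to $(c_1+gc_2-gc_1,c_1)$. So ${\rm var}(c)=(-gx,x)$ with $x=c_1-c_2$, and var is bijective. The map $\Phi\ra H^1(Z',\W)$ is $-(g+1)$, so $\tau$ acts on $\Phi$ as $1-(g+1)=-g$. \qed

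We need one local model. Let $\E$ be the local system on ${\rm Spec}\,\Q[t,t^{-1}]$ which is the extension of $\F_p$ by $\mu_p$ defined by $t^{1/p}$. It has an alternating pairing with values in $\mu_p$. Pull it back to the curve $y^2=t+\lambda^2$ over $\Q((\lambda))$. The two punctures $y=\pm\lambda$ collide at $\lambda=0$.

By Lemma 2b), the corresponding space $\Phi$ of vanishing cycles is a line $\Lambda$ over $\F_p$ with a nondegenerate symmetric form. Inertia acts on it by the square of the half twist, hence trivially. So the Galois action is through a character of $G_\Q$ of order at most $2$. We twist $\E$ by this character and multiply its pairing by a constant, so that
\begin{equation}\label{model}
\Lambda\simeq\F_p,\ \hbox{with trivial action and form }\ xy.
\end{equation}
In a suitable symplectic basis, the fundamental group still acts on $\E$ by matrices $\pm\left(\begin{smallmatrix}\omega&*\\0&1\end{smallmatrix}\right)$, where $\omega$ is the cyclotomic character modulo $p$.

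\subsection{The auxiliary curve}

Choose nonzero $\Delta$-spaces $U_1,\dots,U_l$ whose classes generate $\KK_\Delta$. Repeating some of them, we may assume that $U=U_1\perp\dots\perp U_l$ has dimension at least $4$. Let $P$ be the symplectic plane over $\F_p$, on which $a\in\F_p^*$ acts by ${\rm diag}(a,1)$. Then
$$W=U\otimes_{\F_p}P$$
is a $(-\eps)$-space of even dimension $r\geq8$, on which $\hat\Delta\times\F_p^*$ acts by semisimilitudes.

Let $\Gamma$ be ${\rm SL}_r(q)$, ${\rm SU}_r(q)$, the full orthogonal group ${\rm O}(W)$, or ${\rm Sp}(W)$, in the cases L, U, Sp, O respectively. Its derived group $\Gamma_0$ is perfect. It is absolutely irreducible on $W^\natural$, and its traces generate $k'$. The group $\Gamma$ contains a pseudo-reflection $g_0$ of $W^\natural$: we take a reflection in case Sp and a transvection otherwise. Put
$$\Pi=\Gamma\rtimes(\Delta\times\F_p^*).$$

Let $C$ be a smooth, projective, geometrically connected curve over $K$, and $\Sigma$ a finite set of closed points. A local system $\W$ on $C-\Sigma$ is {\it admissible} if it comes from a homomorphism $\pi_1(C-\Sigma)\ra\Pi$ that lifts $(\varphi,\omega)$ and has geometric image $\Gamma$. It has fibre $W$, and its pairing has multiplier $\mu\omega$. By Poincar\'e duality, $H^1(C,\W)$ is then a twisted space.

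We single out $l+1$ types of points $s\in\Sigma$.
\begin{itemize}
\item {\it Type $i$}, for $1\leq i\leq l$. The point is rational. For some local parameter $t=t_s$, the restriction of $\W$ to $K((t))$ is $(U_i\otimes\E)\perp(U_i^\perp\otimes P)$, with $U_i^\perp$ taken in $U$.
\item {\it Type $0$.} The residue field is the field $K'$ cut out by $(\varphi,\omega)$. The group $G_{K'((t))}$ acts through $\langle g_0\rangle$, by the Kummer character of $t$.
\end{itemize}
Each type is given by a homomorphism from the local Galois group to $\Pi$.

\medskip

{\sc Lemma 3.-} {\it Some curve $C_1$ carries an admissible local system with a point of each type.}

\medskip

{\it Proof.} Embed $\Pi$ in a symmetric group $\Sym_c$. Choose distinct closed points $z_0,\dots,z_l$ of the affine line, with residue fields $K',K,\dots,K$. Type $i$ defines an \'etale algebra of degree $c$ over the completion at $z_i$. At three further rational points, choose algebras whose inertia groups are generated by a $c$-cycle, a $(c-1)$-cycle and a transposition.

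By weak approximation and Krasner's lemma, a single polynomial over $K(z)$ induces all these algebras. Its geometric Galois group is $\Sym_c$. Together with $(\varphi,\omega)$, it gives a surjection $G_{K(z)}\ra\Sym_c\times\Delta\times\F_p^*$. The group $\Pi$ embeds in the target, maps onto $\Delta\times\F_p^*$, and meets $\Sym_c$ in $\Gamma$. Its preimage therefore defines a geometrically connected curve $C_1$ with an admissible local system.

After conjugation by an element of $\Sym_c$, the local homomorphism at $z_i$ is the prescribed one, with values in $\Pi$. So $C_1$ has a point above $z_i$ with the same completion and of type $i$. \qed

We know nothing about the class of $H^1(C_1,\W)$. The next proposition lets us remove this unknown by passing to a cover. Put $\eta=[{\bf H}(W)]$, where $\hat G$ acts on $W$ through $\hat\Delta\times\F_p^*$. This class has dimension $2r$.

Let $\W$ be admissible on $C-\Sigma$. Let $c_1,\dots,c_m\in K$ be distinct, with $m\geq2$, and let $D$ be a divisor of large degree disjoint from $\Sigma$. Let $B$ be the affine space of polynomials
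$$F=y^m+a_1y^{m-1}+\dots+a_m,\qquad a_i\in L(iD),$$
which specialize to $\prod(y-c_i)$ at each point of $\Sigma$. The equation $F=0$ defines a curve $Z_F$ in the total space of $\mathcal O(D)$. It has degree $m$ over $C$ and is totally split above $\Sigma$.

\medskip

{\sc Proposition 1.-} {\it For every $F\in B(K)$ with $Z_F$ smooth,
$$[H^1(Z_F,\W)]=m\,[H^1(C,\W)]+\tbinom m2\deg D\cdot\eta.$$}

{\it Proof.} No $Z_F$ is singular above $\Sigma$. At any other point of $C$, the $2$-jets of $a_m$ and $a_{m-1}$ can be prescribed freely. Hence, outside a subset of codimension $2$ in $B$, the only singularities of $Z_F$ are nodes, near which $\W$ is constant. So the meridians of the discriminant act by products of commuting Dehn twists, which are unipotent. The geometric monodromy therefore lies in $\Omega$, and we may compute the class at any $K((\lambda))$-point.

Take general $h_1,\dots,h_m\in L(D)$ with $h_i=c_i$ on $\Sigma$. The curve $Z_0$ with equation $\prod(y-h_i)=0$ consists of $m$ copies of $C$, meeting in $\binom m2\deg D$ nodes. Let $Z_\lambda$ be its smoothing along a general line of $B$. Put $X_0=\bigoplus W_x$, the sum of the fibres of $\W$ at the geometric nodes. Since $H^0(C,\W)=H^2(C,\W)=0$, normalization and vanishing cycles ([18], XV) give equivariant exact sequences
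$$0\ra X_0\ra H^1(Z_0,\W)\ra H^1(C,\W)^m\ra0,$$
$$0\ra H^1(Z_0,\W)\ra H^1(Z_\lambda,\W)\ra X_0(-1)\ra0.$$
They are compatible with cup products. So $X_0$ is totally isotropic in $H^1(Z_\lambda,\W)$, and $X_0^\perp/X_0$ is the orthogonal sum of $m$ copies of $H^1(C,\W)$.

The action on $X_0$ differs from the diagonal action on a power of $W$ by elements of $\Gamma$ in each block and by permutations of the blocks. These permutations have determinant $1$, because $r$ is even. The elements of $\Gamma$ have determinant $1$ except in case Sp, where $J$ is trivial and only the dimension matters. Lemma 1c) now gives the formula. \qed

Put $\xi=e\eta$. By Lemma 1b), $\xi=4e[U]$, and the group $\KK_\Delta/\Z\xi$ is finite. Choose a multiple $m$ of $2re$ that exceeds its order. Apply Proposition 1 to $C_1$, with $\deg D$ divisible by $e$, and let $C=Z_F$ for a general $F$. By Bertini's theorem, $C$ is smooth and geometrically connected, and the pull-back of $\W$ is admissible. From now on $\W$ denotes this pull-back, and $\Sigma$ the set of its punctures.

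The curve $C$ has at least $m$ points of each type. The class of $H^1(C,\W)$ lies in $e\KK$ and has dimension divisible by $2re$. Hence
\begin{equation}\label{neutral}
[H^1(C,\W)]=a_0\xi\quad\hbox{for some integer }a_0.
\end{equation}
None of these choices depends on $V$.

\subsection{The twists and their class}

Let $d$ be a large multiple of $e$. Since $C$ has rational points, there is a divisor $D$ of degree $d$ disjoint from $\Sigma$. Let $f\in L(2D)$ have simple zeros as a section of $\mathcal O(2D)$, and let $Z_f$ be the double cover $y^2=f$ of $C$. Let $\FF_f$ be the anti-invariant part of $H^1(Z_f,\W)$. Thus
$$\FF_f=H^1(C,\W\otimes\mathcal L_f),$$
where $\mathcal L_f$ is the Kummer sheaf of $\sqrt f$. The orthogonal complement of $\FF_f$ is $H^1(C,\W)$, with its form multiplied by $2$. Multiplying forms by $2$ is an automorphism of $\KK$ that preserves dimension, so it fixes $e\KK$. By (\ref{neutral}),
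\begin{equation}\label{newpart}
[\FF_f]=[H^1(Z_f,\W)]-a_0\xi.
\end{equation}

Let $\Sigma_1\subset\Sigma$ be a set of points of types $1,\dots,l$. Let $\Sigma_2\subset\Sigma-\Sigma_1$ be a set of points of types $0,\dots,l$. Define $A(\Sigma_1,\Sigma_2)$ as the affine space of $f\in L(2D)$ such that
$$f\equiv t_s\bmod t_s^2\quad(s\in\Sigma_1),\qquad f(s)=1\quad(s\in\Sigma-\Sigma_1-\Sigma_2).$$
Let $Y(\Sigma_1,\Sigma_2)$ be its cover obtained by adjoining a square root $y_s\in K(s)$ of $f(s)$ for each $s\in\Sigma_2$. The values $f(s)$ are independent coordinates, so $Y(\Sigma_1,\Sigma_2)$ is again an affine space over $K$. A superscript $0$ will denote the open subset where $f$ has simple zeros and does not vanish on $\Sigma_2$. There the $\FF_f$ form a twisted local system $\FF$.

Over $\C$, the complement of $A^0$ in $A$ has two kinds of components.
\begin{itemize}
\item The irreducible {\it nodal divisor}. At its general point, $f$ has exactly one double zero, and this lies outside $\Sigma$. Its meridian is a Dehn twist, as in Lemma 2a).
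\item The hyperplanes $f(s)=0$, for the geometric points $s$ of $\Sigma_2$. Their meridians are half twists, as in Lemma 2b), with $g$ the inertia generator at $s$.
\end{itemize}
The last hypothesis of Lemma 2 holds, because every subgroup of index at most $2$ in $\Gamma$ contains $\Gamma_0$. The meridians act trivially on $H^1(C,\W)$, so the lemma describes their action on $\FF$.

The Dehn twists are unipotent. So are the squares of the half twists, since $g^2$ is unipotent. Hence the geometric monodromy on $Y^0(\Sigma_1,\Sigma_2)$ lies in $\Omega$, and $\FF$ has a class there. Setting $y_s=1$ shows that this class does not depend on $\Sigma_2$. We denote it by $\kappa(\Sigma_1)$.

\medskip

{\sc Proposition 2.-} {\it If $i(s)$ denotes the type of $s$, then
$$\kappa(\Sigma_1)=(a_0+d/e)\,\xi-\sum_{s\in\Sigma_1}[U_{i(s)}].$$}

{\it Proof.} For $\Sigma_1=\emptyset$, apply Proposition 1 to $F=y^2-f$, with $c_1=1$ and $c_2=-1$. Then use (\ref{neutral}) and (\ref{newpart}).

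In general, take a $K$-point $f_1$ of $A^0(\Sigma_1,\emptyset)$. Take $h\in L(2D)$ equal to $1$ on $\Sigma_1$ and to $0$ on $\Sigma-\Sigma_1$. Then $f=f_1+\lambda^2h$, with $y_s=\lambda$, is a $K((\lambda))$-point of $Y^0(\emptyset,\Sigma_1)$. So $[\FF_f]=\kappa(\emptyset)$.

Above each $s\in\Sigma_1$, the curve $Z_f$ has two punctures in a small disc, and they merge on $Z_{f_1}$. Outside these discs, the two curves and their local systems are the same. Let $\Phi_s$ be the space that Lemma 2b) attaches to the disc above $s$. It is nondegenerate, since the inertia at $s$ is unipotent.

Consider the group $H^1_c$ of the complement of the closed discs. Its image in $H^1(Z_f,\W)$ is the orthogonal complement of $\bigoplus\Phi_s$. It also maps onto $H^1(Z_{f_1},\W)$, because a disc with one puncture has no $H^1$. Both maps respect the forms, and both images are nondegenerate. Therefore
$$H^1(Z_f,\W)\simeq H^1(Z_{f_1},\W)\perp\bigoplus_{s\in\Sigma_1}\Phi_s.$$
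This is the decomposition given by specialization and vanishing cycles ([18], XIII), so it is equivariant. Moreover $\Phi_s$, with its form and its Galois action, depends only on the situation over the henselization at $s$.

There we have $f=h\cdot(t'+\lambda^2)$, with $t'=f_1/h$. The units $h$ and $t'/t_s$ are congruent to $1$, so the first is a square and the second is a $p$-th power. We are thus in the local model of \S3.1, tensored with $U_{i(s)}$, plus an unramified summand that has no vanishing cycles. By (\ref{model}), $\Phi_s\simeq U_{i(s)}\otimes\Lambda\simeq U_{i(s)}$. We conclude by (\ref{newpart}). \qed

\subsection{The monodromy}

Fix a point $s_0$ of type $0$.

\medskip

{\sc Proposition 3.-} {\it For $d$ large, the geometric monodromy group of $\FF$ on $Y^0(\Sigma_1,\{s_0\})$ is $\Omega$.}

\medskip

We use two known results.

\medskip

(R) {\it Let $\mathcal P$ be a simple perverse sheaf on a complex projective space. The perverse cohomology sheaves of its Radon transform have, all together, at most one non-constant simple constituent} ([15], \S5).

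The proof works with any field of coefficients. The complement of the incidence variety is affine over both factors, so by Artin's vanishing theorem the transform is exact modulo constant sheaves. The inversion formula then shows that it is an equivalence modulo constant sheaves.

\medskip

(C) {\it Let $p$ be odd and $n>8$. Let $M_0\subset{\rm GL}_n(\bar\F_p)$ be a finite irreducible group generated by transvections, or by reflections of order $2$. Then $M_0$ is monomial, or it is $\Sym_{n+1}$ or $\Sym_{n+2}$ on the deleted permutation module, or its derived group is conjugate to a group ${\rm SL}_n$, ${\rm SU}_n$, ${\rm Sp}_n$ or $\Omega_n^{(\pm)}$ over a finite field, in its natural representation} (Zalesskii and Serezhkin [16], Wagner [17]).

\medskip

{\it Proof of Proposition 3.} We work over $\C$. We replace $\W$ and $\FF$ by their natural modules, with scalars extended to $\bar\F_p$. Put $A'=A(\Sigma_1,\emptyset)$ and $A=A(\Sigma_1,\{s_0\})$. Let $M'\subset M$ be the monodromy groups on $A'^0$ and $A^0$.

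\medskip

{\it Step 1: $M'$ is irreducible.} Let $C'$ be the complement in $C$ of $\Sigma$ and of the support of $D$. On the surface $X=C'\times\mathbf G_m$, with coordinates $(u,x)$, consider the irreducible local system $\mathcal G=\W\boxtimes\mathcal L_x$.

The functions $x-f(u)$, for $f\in A'$, span a space that contains $L(2D-\Sigma-\Sigma_1)$. For $d$ large they embed $X$ in a projective space, and $A'$ is a dense open subset of the dual space. The hyperplane section corresponding to $f$ is the graph of $f$. Let $\mathcal P$ be the intermediate extension of $\mathcal G[2]$. By transversality, its cohomology on a general hyperplane is, up to shift, that of the direct image of $\W\otimes\mathcal L_f$ on $C$. By (R), $\FF$ has at most one nontrivial composition factor.

Now let $\mathcal C=\{(f,u)\in A'\times C':f(u)\neq0\}$. The map $(f,u)\mapsto(u,f(u))$ makes $\mathcal C$ an affine bundle over $X$. Neither factor of $\mathcal G$ has sections, so the K\"unneth formula gives $H^1(\mathcal C,\mathcal G)=0$.

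The sheaf $\mathcal G$ has no sections on any fibre $\mathcal C_f$ of $\mathcal C\ra A'$. By the Gysin sequence, $H^1$ therefore stays zero when we remove the fibres above a proper closed subset of $A'$. By the Leray spectral sequence, the local system formed by the cohomology groups $H^1$ of the open curves $\mathcal C_f$ has no invariants. It contains $\FF$, so $\FF$ has no invariants. The same argument for $\W^\vee$ shows that $\FF$ has no coinvariants.

Thus the socle and the cosocle of $\FF$ both equal its only nontrivial composition factor, and $\FF$ is irreducible.

\medskip

{\it Step 2: $M$ is primitive.} The group $M'$ is generated by Dehn twists, and these satisfy $(\tau-1)^2=0$. Suppose that such an element permutes the summands of a direct sum decomposition. If it moved one of them, it would permute $p\geq3$ of them cyclically, and $(\tau-1)^2$ would be nonzero. So $M'$ fixes each summand. By Step 1, $M'$ and $M$ are primitive.

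\medskip

{\it Step 3: $M$ normalizes a classical group.} By Lemma 2b), a half twist at $s_0$ is a reflection if $g_0$ is a transvection, and a transvection if $g_0$ is a reflection. Let $M_0$ be its normal closure in $M$. By primitivity, $\FF$ is isotypic under $M_0$. Since $M_0$ contains a pseudo-reflection, the multiplicity is $1$. So (C) applies to $M_0$, with $n=\dim\FF$.

Suppose that $M_0$ is monomial. Its image in $\Sym_n$ is transitive and generated by transpositions, so it is $\Sym_n$. Its diagonal subgroup is then its solvable radical. This subgroup is abelian and normal in $M$, hence scalar. So $M_0$ is generated by scalars and $n-1$ pseudo-reflections, and it has a stable line. This is absurd.

Suppose that $M_0$ is symmetric. Its normalizer is its product with the scalars, so a Dehn twist $\tau$ is a permutation of order $p$. Let $v_1,v_2,\dots$ be the permutation basis. Take $i$ moved by $\tau$ and $j\notin\{i,\tau^{-1}i,\tau^{-2}i\}$. The vector $(\tau-1)^2(v_i-v_j)$ is nonzero and has at most six nonzero coordinates. So it is nonzero in the deleted module, which is absurd.

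Hence $M_1=[M_0,M_0]$ is a classical group. Let $k_1\subset k'$ be the field generated by its traces. The quotient of its normalizer by $M_1$ is solvable and has no element of order $p$. So $M_1$ contains the Dehn twists and all perfect subgroups of $M$.

\medskip

{\it Step 4: $M_1=\Omega$.} Let $\tau$ be a Dehn twist. By Lemma 2a), $(\tau-1)\FF$ is identified, up to sign, with the fibre of $\W$ at the double zero of $f$.

The pairs $(f,u)$, with $f\in A$ having a double zero at $u\notin\Sigma$, form an affine bundle over $C-\Sigma$. So every loop in $C-\Sigma$ is homotopic to the path of the double zero along some loop in the generic part of the nodal divisor. Push that loop off the divisor. We obtain an element of $M$ that commutes with $\tau$ and acts on $(\tau-1)\FF$ by the monodromy of $\W$, up to sign. Taking the last term of the derived series, we find a subgroup of $M_1$ that centralizes $\tau$ and induces $\Gamma_0$ on $(\tau-1)\FF$.

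This subspace is defined over $k_1$. The traces of $\Gamma_0$ generate $k'$, so $k_1=k'$. Next, suppose that $M_1$ preserves a nondegenerate bilinear or hermitian form. Then
$$((\tau-1)v,(\tau-1)w)\longmapsto((\tau-1)v,w)$$
is a nondegenerate $\Gamma_0$-invariant form on $(\tau-1)\FF$, bilinear or sesquilinear accordingly.

In case L, $\Gamma_0$ preserves no such form, so $M_1={\rm SL}_n(q)$. In case U, $\Gamma_0$ preserves no bilinear form while $M_1$ preserves a hermitian one, so $M_1={\rm SU}_n(q)$. In cases Sp and O, $M_1$ preserves the given bilinear form and $k_1=k$. In every case $M_1=\Omega$.

Finally, $Y^0\ra A^0$ is geometrically an abelian cover, and $\Omega$ is perfect. So the monodromy on $Y^0$ contains $\Omega$. We saw in \S3.3 that it lies in $\Omega$. \qed

\subsection{End of the proof}

Let $V$ be a $\Delta$-space. The classes $[U_i]$ generate the group $\KK_\Delta/\Z\xi$, whose order is less than $m$. So there are integers $a$ and $0\leq a_i<m$ with
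$$[V]+\sum_{i=1}^l a_i[U_i]=a\xi.$$
Let $\Sigma_1$ consist of $a_i$ points of type $i$, for each $i$, and put $d=e(a-a_0)$. Then $d$ tends to infinity with $\dim V$, and there are only finitely many possibilities for $\Sigma_1$. So Propositions 2 and 3 apply once $\dim V$ is large enough. On $Y^0(\Sigma_1,\{s_0\})$, the system $\FF$ has class $[V]$ and geometric monodromy group $\Omega$. This proves Theorem 1'', and Theorem 1 with it. \qed

\section{Proof of Theorems 1', 2 and 2'}

We first construct the bounded supplement. Write $V=V_1\perp V_2\perp\dots\perp V_2$, where $V_2$ is a hyperbolic plane and $\dim V_1$ is $2$ or $3$. Consider the pairs in $\A(V_1)\times\A(V_2)$ whose two entries have the same type. They act on $V$, the second entry acting on every copy of $V_2$.

All types occur for $V_2$. By Witt cancellation, every type that occurs for $V$ therefore occurs for $V_1$. Moreover $\nu$ is onto on $I(V_1)$. So the image $\mathcal B$ of these pairs in $\Aut S$ maps onto $\Out S$. Its order is at most a constant $b(q)$. In particular $|\Out S|\leq b(q)$.

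\medskip

{\it Proof of Theorem 1'.} Let $\alpha:G_K\ra\Out(S^a)=\Out S\wr\Sym_a$ be the outer action. It suffices to lift $\alpha$ over an open subset of an affine space, with geometric image $S^a$, since we can then restrict to a general line. Taking a product over the orbits, we may assume that $G_K$ permutes the factors transitively.

We now use the standard reduction to one factor ([5], Chapter IV). The homomorphism $\alpha$ is induced from some $\alpha_1:G_{K_1}\ra\Out S$, with $[K_1:K]=a$. This lifts to $\rho_0:G_{K_1}\ra\Aut S$ with image of order at most $b(q)$. In the split case we use a complement. In the projective case $G_{K_1}$ is also projective, and we lift to $\mathcal B$. Theorem 1 gives a homomorphism $\rho_1$ on $G_{K_1(T)}$.

Let $Y\simeq\mathbf A^a_K$ be the Weil restriction of $\mathbf A^1_{K_1}$. Pull $\rho_1$ back along the canonical map $Y_{K_1}\ra\mathbf A^1_{K_1}$, and induce from $K_1$ to $K$. We obtain a homomorphism $G_{K(Y)}\ra\Aut S\wr\Sym_a$, which lifts $\alpha$ after a conjugation. Over $\bar K$ it describes a product of $a$ connected $S$-covers in independent variables. So its geometric image is $S^a$. \qed

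{\it Proof of Theorem 2.} Choose a series $N=N_0\supset N_1\supset\dots\supset N_c=1$ of normal subgroups of $E$, each quotient being a power of a simple group. By Theorem 1', the problem for $E/N_1$ has a regular solution over $K(T_1)$. This solution defines an embedding problem over $K(T_1)$ with kernel $N_1/N_2$, to which Theorem 1' applies again.

After $c$ steps we have a solution over $K(T_1,\dots,T_c)$ whose geometric image is $N$, and we restrict it to a general line. For the last assertions, take $K=\Q$ and use Hilbert's irreducibility theorem, or take $K=\Q(T')$ and restrict once more to a line. \qed

{\it Proof of Theorem 2'.} Let $S\subset E\subset\Aut S$. Then $\mathcal B\cap E$ is a supplement to $S$ in $E$. Let $E_0$ be a minimal supplement contained in it. By minimality, $E_0\cap S$ lies in the Frattini subgroup of $E_0$, so it is nilpotent. As $\Out S$ is solvable, $E_0$ is solvable.

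By Shafarevich's theorem ([20], Chapter IX), every number field $K$ admits a surjection $\rho_0:G_K\ra E_0$. Theorem 1 gives a surjection $G_{K(T)}\ra SE_0=E$, and Hilbert's theorem completes the proof. \qed

\section{Shafarevich's conjecture for large kernels}

We prove Theorem 3. By induction, we may assume that the kernel $N$ is a minimal normal subgroup of $E$. If $N$ is a power of a large group, apply Theorem 1' and specialize.

Otherwise $N$ is abelian, and we use the classical argument. By projectivity, $\varphi$ lifts to a homomorphism $G_K\ra E$. Let $E_0$ be its image. The split problem $N\rtimes E_0\ra E_0$ has abelian kernel, so it has a solution over the Hilbertian field $K$ ([19], \S16.4). Composing with the surjection $N\rtimes E_0\ra E$ solves the given problem. \qed

By Matzat's theorem ([5], Chapter IV), the same induction also allows composition factors that have a GAR realization over $K$, such as $A_m$ for $m\neq6$.

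\section{Other cases}

1) {\it Theorem 1 also holds with $\Omega(V)$ in place of $S$ and $\A(V)$ in place of $\Aut S$.} Indeed, if $\rho_0$ has image $\Delta\subset\A(V)$, take $\hat\Delta=R^*\rtimes\Delta$. Then restrict the twisted local system of Theorem 1'' along $\Delta\ra\hat\Delta$, instead of dividing by $R^*$. This treats the kernels ${\rm SL}_n(q)$, ${\rm SU}_n(q)$, ${\rm Sp}_n(q)$ and $\Omega^{(\pm)}_n(q)$.

\medskip

2) {\it The hypothesis of Theorem 1' cannot simply be dropped.} Take $S={\rm PSL}_n(9)$ with $n\equiv2\bmod4$. Consider the involution of $\Out S$ given by the field automorphism times a matrix of non-square determinant. A semilinear map whose square is scalar can be rescaled to have square $1$. By Hilbert's Theorem 90, its matrix then has square determinant. So our involution does not lift to an involution of $\Aut S$, and the corresponding problem over $\mathbf R$ has no regular solution.

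\medskip

{\sc Remarks.-} 1) Even values of $q$ are not covered, and in particular the groups ${\rm L}_n(2)$ are not. The proof uses the quadratic Kummer sheaf, which is trivial modulo $2$.

2) We have not made $n_0(q,b)$ explicit. The construction gives a bound far above the linear bounds of [6], [7] and [8] for the groups treated there. It says nothing about groups of bounded rank over growing fields.

3) We control the fibres of our solutions only modulo $S$. The Beckmann--Black problem, which prescribes a whole fibre, is not settled here for these groups.

\bigskip

{\sc References.-}

[1] J.-F. Mestre, Correspondances compatibles avec une relation binaire, rel\`evement d'extensions de groupe de Galois ${\rm L}_3(2)$ et probl\`eme de Noether pour ${\rm L}_3(2)$, arXiv preprint, February 2004.

[2] J.-F. Mestre, Extensions r\'eguli\`eres de $\Q(T)$ de groupe de Galois $\tilde A_n$, J. Algebra 131 (1990), 483--495.

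[3] P. D\`ebes and B. Deschamps, The regular inverse Galois problem over large fields, in Geometric Galois Actions 2, London Math. Soc. Lecture Notes 243 (1997), 119--138.

[4] F. Pop, Embedding problems over large fields, Ann. of Math. 144 (1996), 1--34.

[5] G. Malle and B. H. Matzat, Inverse Galois Theory, Springer, 1999.

[6] H. V\"olklein, Groups as Galois Groups, Cambridge University Press, 1996.

[7] M. Dettweiler and S. Reiter, An algorithm of Katz and its application to the inverse Galois problem, J. Symbolic Comput. 30 (2000), 761--798.

[8] M. Dettweiler and S. Reiter, On Galois realizations of special linear groups, arXiv:2309.14115.

[9] S. Nesterov, Simple Lie groups of type $A_n$ as Galois groups over $\Q$, arXiv:2604.27402.

[10] D. Zywina, The inverse Galois problem for orthogonal groups, arXiv:1409.1151.

[11] N. Katz, Twisted $L$-Functions and Monodromy, Ann. of Math. Studies 150, 2002.

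[12] C. Hall, Big symplectic or orthogonal monodromy modulo $\ell$, Duke Math. J. 141 (2008), 179--203.

[13] A. Lucchini, F. Menegazzo and M. Morigi, On the existence of a complement for a finite simple group in its automorphism group, Illinois J. Math. 47 (2003), 395--418.

[14] P. Kleidman and M. Liebeck, The Subgroup Structure of the Finite Classical Groups, London Math. Soc. Lecture Notes 129, 1990.

[15] J.-L. Brylinski, Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques, Ast\'erisque 140--141 (1986), 3--134.

[16] A. E. Zalesskii and V. N. Serezhkin, Linear groups generated by transvections, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976); Finite linear groups generated by reflections, ibid. 44 (1980).

[17] A. Wagner, Determination of the finite primitive reflection groups over an arbitrary field of characteristic not 2, I--III, Geom. Dedicata 9 (1980) and 10 (1981).

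[18] P. Deligne and N. Katz, Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II), Lecture Notes in Math. 340, Springer, 1973.

[19] M. Fried and M. Jarden, Field Arithmetic, third edition, Springer, 2008.

[20] J. Neukirch, A. Schmidt and K. Wingberg, Cohomology of Number Fields, second edition, Springer, 2008.

\end{document}
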